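\documentclass[12pt,twoside]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{thm}{{\sc Theorem}}[section]
\newtheorem{prop}[thm]{{\sc Proposition}}
\newtheorem{lem}[thm]{{\sc Lemma}}
\newtheorem{cor}[thm]{{\sc Corollary}}
\newtheorem{defn}[thm]{{\sc Definition}}
\newtheorem{question}[thm]{{\sc Question}}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\MM}{{\mathbb M}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Aut}{{\rm Aut}}

\title[Conical Lagrangian fibrations]{Conical Lagrangian fibrations and Hitchin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to Hitchin's construction of integrable systems.
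Consider a $\CC^*$-equivariant Lagrangian fibration over an affine space
with at least ten Hamiltonians of top weight. Under three conditions on
its monodromy and discriminant, we construct a fixed curve and a root
system such that the fibres are isogenous to the generalized Prym
varieties of cameral covers of this curve. The action variables are the
periods of the tautological one-form. No curve and no Lie algebra
appears in the hypotheses.
\end{abstract}

\maketitle

\section{Introduction}

The objects of this note are the following.

\begin{defn}
Let $\CC^*$ act on $B=\CC^n$ with positive weights $d_1,\dots,d_n$, and
let $B^\circ\subset B$ be an invariant Zariski open set whose complement
has codimension at least two. Let $X$ be a smooth quasi-projective
$\CC^*$-variety with an algebraic symplectic form $\sigma$ of weight
$l>0$. A conical Lagrangian fibration is an equivariant projective
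surjection $f:X\to B^\circ$ whose general fibre is connected and
Lagrangian.
\end{defn}

\noindent
Let $\VV$ be the local system with fibres $H^1(X_b,\QQ)$ on the set of
regular values. We write $\Delta\subset B$ for the union of the
irreducible hypersurfaces around which $\VV$ has nontrivial monodromy.
Put $h=\max d_i$, let $E\subset B$ be the subspace of weight $h$, and
put $m=\dim E$. Integration of $\sigma$ over a flat family of one-cycles
$\gamma$ in the fibres gives a closed local one-form $\theta_\gamma$ on
$B$. Its unique primitive of weight $l$ is the {\it action variable\/}
$a_\gamma$.

\begin{defn}
Let $\Sigma$ be a smooth projective curve and $D\subset\Sigma$ a finite
set. Let $R$ be a root system spanning a $\QQ$-vector space $\hh$, with
Weyl group $W$. A cameral datum of type $R$ on $(\Sigma,D)$ consists of
a smooth connected Galois cover $C\to\Sigma$ with group
$W\subset\Gamma\subset\Aut(R)$ and a form
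$\lambda\in(H^0(C,K_C)\otimes\hh)^\Gamma$ such that:
\begin{enumerate}
\item $C/W\to\Sigma$ is \'etale outside $D$.
\item $\langle\alpha,\lambda\rangle\ne0$ for every root $\alpha$.
\item For every homogeneous $\Aut(R)$-invariant polynomial $p$, the
pluricanonical form $p(\lambda)$ on $\Sigma$ has no pole outside $D$.
\end{enumerate}
Its Prym variety is the identity component of
$({\rm Jac}(C)\otimes{\mathbb Z}R)^\Gamma$.
\end{defn}

\noindent
Thus $C$ is the normalization of the cameral cover of a Higgs field with
poles in $D$, for the semisimple Lie algebra of type $R$ twisted by
$C/W$. Such Prym varieties are, up to isogeny, the abelian parts of the
fibres of Hitchin systems \cite{hitchin,donagi,DG,markman}. We prove the
following converse.

\begin{thm}\label{main}
Let $f$ be a conical Lagrangian fibration with $m\ge10$. Assume that:
\begin{enumerate}
\item[(H1)] The local monodromy at general points of $\Delta$ is unipotent.
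\item[(H2)] $\VV$ is irreducible.
\item[(H3)] $E\not\subset\Delta$, and $\Delta\cap E$ is not a union of
hyperplanes of $E$.
\end{enumerate}
Then there are a curve $\Sigma$, a finite set $D\subset\Sigma$, a root
system $R$ and, for general $b\in B$, a cameral datum $(C_b,\lambda_b)$
of type $R$ on $(\Sigma,D)$. These data vary holomorphically, locally in
$b$, and have the following properties.
\begin{enumerate}
\item The isomorphism class of $C_b/W\to\Sigma$ is independent of $b$.
If $p$ is a homogeneous $\Aut(R)$-invariant polynomial of degree $k$,
then $b\mapsto p(\lambda_b)$ is a polynomial map
$B\to H^0(\Sigma,K_\Sigma(D)^{\otimes k})$ of weight $kl$.
\item $X_b$ is isogenous to the Prym variety of $C_b$.
\item For a suitable identification of rational homology given by these
isogenies, the action variables are the periods of $\lambda_b$. The
derivative of $[\lambda_b]$ is an isomorphism
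$$
T_bB\cong(H^0(C_b,K_{C_b})\otimes\hh)^\Gamma .
$$
\end{enumerate}
\end{thm}

\noindent
{\sc Remark 1. \quad} Matsushita \cite{matsu} proved that
$R^if_*{\mathcal O}_X\cong\Omega^i_S$ for a Lagrangian fibration
$X\to S$ of projective manifolds. For this purpose he described the
singular fibres over points of codimension one; see also \cite{HO}. His
question whether the base of an irreducible symplectic manifold is a
projective space has now been settled \cite{hwang,openai,liu}. We are
concerned with the other problem that his paper opens, the singular
fibres in higher codimension. For $n=1$, the conical fibrations with a
singular fibre are the isotrivial models of Kodaira's types $II$, $III$,
$IV$, $I_0^*$, $IV^*$, $III^*$ and $II^*$. For $n>1$ the basic examples
are Hitchin systems, whose central fibres are the global nilpotent
cones. Theorem \ref{main} says that, in its range, every example is
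described by Higgs fields on a curve. In physics, conical fibrations are
called scale invariant Seiberg--Witten geometries, and those coming from
Hitchin systems form class $\mathcal S$ \cite{gaiotto}.

\vspace{3mm}
\noindent
{\sc Example. \quad} Consider the Hitchin system of ${\rm SL}_k$ on a
curve $\Sigma$ of genus $g\ge2$ with $(2k-1)(g-1)\ge10$. Here $l=1$,
$E=H^0(\Sigma,K_\Sigma^k)$ and $m=(2k-1)(g-1)$. Picard--Lefschetz theory
for the spectral curves gives (H1) and (H2). The spectral curve of
$v\in E$ is singular exactly when $v$ has a multiple zero. So
$\Delta\cap E$ is the cone over the dual variety of the $k$-canonical
curve, and (H3) holds.

\vspace{3mm}
\noindent
{\sc Remark 2. \quad} Hurtubise \cite{hurtubise} and Hurtubise--Markman
\cite{HM} reconstruct the geometry behind an integrable system whose
fibres are {\it assumed\/} to be Jacobians or Prym varieties satisfying
a rank condition. The work closest to ours in method is that of Fu, Wang
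and Zheng \cite{FWZ} on compact hyperk\"ahler manifolds of dimension at
least $20$. We take from them the idea of evaluating sections defined
over lines in the base, and the strategy, based on tangent lines and cup
products, for finding an evaluation map whose image is a curve. Section
4 adapts that strategy, with full proofs since our setting differs.
What is new here is the behaviour of these sections on a cone. They are
Lagrangian when the direction of the line is fixed. This forces a curve
independent of $b$ to appear, and leads to the Weyl group and to the
whole Prym variety. The mechanism recalls the spectrality of B\"acklund
transformations \cite{KS}.

\vspace{3mm}
\noindent
The proof also restricts the shape of the discriminant.

\begin{cor}\label{discriminant}
Under the assumptions of Theorem \ref{main}, for general $b$ every
irreducible component of $\Delta\cap(b+E)$ is a hyperplane or the affine
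part of the dual variety of a curve.
\end{cor}

\noindent
{\sc Remark 3. \quad} Theorem \ref{main} falls short of a classification
of all conical fibrations. It says nothing when $m\le9$, and it
determines the fibres only up to isogeny. Moreover, we do not prove that
the cameral covers are smooth outside $D$ before normalization. So the
conclusion allows the integrable systems carried by equisingular strata
of a Hitchin base, as in \cite{critical}.

\begin{question}
In Theorem \ref{main}, is $h/l$ the Coxeter number of the components of
$R$? Which other fibrations occur for $m\le9$?
\end{question}

\noindent
Section 2 studies sections over the lines parallel to $E$. Section 3
contains the proofs of Theorem \ref{main} and Corollary
\ref{discriminant}. They use the existence of a section of rank one,
which is proved in Section 4.

\section{Preliminary}

From now on we keep the assumptions of Theorem \ref{main}. Let
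$x_1,\dots,x_n$ be linear coordinates on $B$ of weights $d_1,\dots,d_n$.
Over the regular values, contraction with $\sigma$ gives an isomorphism
$\theta$ from $T_B$ to the Hodge bundle. We use the following form of
Matsushita's results.

\begin{thm}[{\cite[Proposition 3.3, Lemma 4.2 and their proofs]{matsu}}]
At a general point of a hypersurface around which the monodromy $T$ is
unipotent, $\theta$ extends to an isomorphism from $T_B$ to the
canonical extension of the Hodge bundle. Moreover
${\rm rank}(T-1)\le1$.
\end{thm}

\noindent
The variation of Hodge structure $\VV$ extends to $U=B\setminus\Delta$,
and by Hartogs' theorem $\theta$ is an isomorphism on all of $U$. Hence
the abelian scheme of translations of the fibres extends to
$$
A=T^*U/\{\theta_\gamma\}\longrightarrow U .
$$
Over general points of $\Delta$ it extends to a semiabelian scheme with
Lie algebra $T^*B$. We write covectors as $\sum y_i\,dx_i$. Then
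$\theta(w)=\sum w_i\,dy_i$ on $A_b$ for $w\in T_bB=B$, and $c\in\CC^*$
acts on $A$ by
\begin{equation}\label{action}
(x_i,y_i)\longmapsto(c^{d_i}x_i,\ c^{\,l-d_i}y_i).
\end{equation}
With the Euler field $\varepsilon=l^{-1}\sum d_ix_i\,\partial/\partial x_i$
we have $a_\gamma=\theta_\gamma(\varepsilon)$.

Let $\delta$ be a reduced equation of $\Delta$. For
$v\in E\setminus\Delta$, the leading coefficient of the polynomial
$\delta(b+tv)$ is $\delta(v)$. We call the line $\ell=b+\CC v$ {\it
transversal\/} if $v\in E\setminus\Delta$ and this polynomial has simple
roots. By a general line we always mean a general line parallel to $E$.

\begin{lem}\label{dense}
The monodromy group of $\VV$ is Zariski dense in ${\rm Sp}_{2n}$. So is
the monodromy group on a general coset of $E$, and on a general line.
\end{lem}

\noindent
{\sc Proof. \quad} Since $B$ is simply connected, the group is generated
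by transvections. By (H2), their vanishing vectors span the fibre $V$,
and the graph joining non-orthogonal vanishing vectors is connected.
Identify $\mathfrak{sp}(V)$ with ${\rm Sym}^2V$. The Lie algebra of the
Zariski closure contains the square of each vanishing vector. Taking
brackets along paths in the graph, we find that it contains the product
of any two of them. So it is $\mathfrak{sp}(V)$.

The monodromy group of a general coset is a normal subgroup containing a
transvection, so it is also dense. By Zariski's theorem, a general line
in the coset has the same monodromy group. \qed

\vspace{2mm}
\noindent
It follows from \cite{andre} that $H^1(A_b,\QQ)$ has Mumford--Tate group
${\rm GSp}_{2n}$ for very general $b$. For such $b$, the variety $A_b$
is simple and has no endomorphisms other than integers. In particular, a
nonconstant map from a smooth projective variety to $A_b$ is injective
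on $H^1$ and on holomorphic one-forms.

We write $j$ for the inclusion of the open set on which a local system
is defined. For a transversal line put
$M_\ell=H^1(\ell\cup\{\infty\},j_*\VV)$.

\begin{lem}\label{lines}
We have $d_i>l$ for all $i$. For a general line $\ell$, the monodromy at
infinity has no eigenvalue $1$, and $M_\ell$ is of Hodge type $(1,1)$.
\end{lem}

\noindent
{\sc Proof. \quad} Put $t=r^{-h}$. Writing the $\CC^*$-action with a
dot, we have
\begin{equation}\label{rescale}
b+tv=r^{-1}\cdot(v+r\cdot b).
\end{equation}
Since $v\in U$, the pullback of $A$ to the $r$-line has good reduction
at $r=0$. By (\ref{action}), the forms
$r^{\,l-d_i}\theta(\partial/\partial x_i)$ are a frame of the Hodge
bundle there. So the extended Hodge bundle on the projective $r$-line is
${\mathcal F}=\bigoplus{\mathcal O}(d_i-l)$. By \cite{zucker},
$H^1(K_{\PP^1}\otimes{\mathcal F})$ is a Hodge component of
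$H^2(\PP^1,j_*\VV)$, which vanishes by Lemma \ref{dense}. Hence $d_i>l$.

The eigenvalues at infinity are $\exp(\pm2\pi\sqrt{-1}(d_i-l)/h)$, and
$0<(d_i-l)/h<1$. Finally, by \cite{zucker}, $M_\ell^{2,0}$ consists of
the square integrable forms
$\sum g_i(t)\,\theta(\partial/\partial x_i)\,dt$ with $g_i$ entire. Near
infinity the squared norm of such a form is comparable to
$\sum|g_i|^2|t|^{2(l-d_i)/h}$. The exponents are greater than $-2$, so
all $g_i$ vanish. \qed

\vspace{2mm}
\noindent
The spaces $M_\ell$ form a local system $\MM$ on the set of transversal
lines. It carries a lattice and a definite form, so its monodromy is
finite. Since $A|_\ell$ has no fixed part, its Mordell--Weil group is
finitely generated. By the theorem on normal functions \cite{zucker},
this group tensored with $\QQ$ is $M_\ell$.

We spread out the sections from the geometric generic line and pass to
multiples. This gives a monodromy invariant lattice $\Lambda$ in a fibre
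$M$ of $\MM$, and for each $s\in\Lambda$ a multivalued algebraic map
$$
(b,v)\longmapsto s(b,v)\in A_b
$$
on a dense open subset of $B\times E$. It depends on $v$ only through
$[v]\in\PP(E)$, and $t\mapsto s(b+tv,v)$ is a rational section of class
$s$. The assignment is additive, injective and compatible with
monodromy. We may assume that all these sections extend to the
semiabelian scheme over $\Delta$.

Let $y=\sum y_i(b,v)\,dx_i$ be a local lift of $s(b,v)$ to $T^*U$. For
$u\in E$ and $w\in B$ put
$$
Q_s(u,w)=\sum_{i,k}u_kw_i\,\frac{\partial y_i}{\partial v_k}.
$$
This is the value on $u$ of the pullback of $\theta(w)$ by
$v\mapsto s(b,v)$. The {\it rank\/} of $s$ is the generic rank of $Q_s$.

\begin{prop}\label{identities}
\begin{enumerate}
\item $y_i(c\cdot b,v)=c^{\,l-d_i}y_i(b,v)$ for $c$ near $1$.
\item For fixed $v$, the one-form $y$ is closed.
\item $Q_s$ is symmetric on $E\times E$, and $Q_s(u,v)=0$ at the point
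$(b,v)$ for all $u\in E$.
\end{enumerate}
\end{prop}

\noindent
{\sc Proof. \quad} The element $c$ carries a line to a parallel line, and
sections to sections. A section is determined by its class up to a
finite group. So (1) follows from (\ref{action}) by continuity.

Let $(b,v)$ vary in a small ball $\Omega$ around a general point. Let
$\sum Y_i\,dx_i$ be a local lift of the value of the section at $b+tv$,
and put
$$
\tau=d\Bigl(\sum_iY_i\,d(b_i+tv_i)\Bigr).
$$
The forms $\theta_\gamma$ are closed, so $\tau$ does not depend on the
lift. Holomorphic lifts exist also over $\Delta$, because the
semiabelian scheme has Lie algebra $T^*B$. Thus $\tau$ is holomorphic on
$\Omega\times\CC$. Its coefficients of $db_k\wedge db_i$,
$db_k\wedge dt$ and $dv_k\wedge dt$ are
$$
\frac{\partial Y_i}{\partial b_k}-\frac{\partial Y_k}{\partial b_i},\qquad
\frac{\partial}{\partial b_k}\sum v_iY_i-\frac{\partial Y_k}{\partial t},\qquad
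\frac{\partial}{\partial v_k}\sum v_iY_i-\frac{\partial(tY_k)}{\partial t}.
$$
Near $t=\infty$ we use (\ref{rescale}). A rational section of an abelian
scheme over a smooth variety is regular, so the rescaled section extends
across $r=0$. Hence we can choose the lift with
$Y_i=r^{\,d_i-l}Y_i'$, where $Y_i'$ is holomorphic in $(b,v,r)$. Now
$d_i>l$ and $t\,\partial/\partial t=-h^{-1}r\,\partial/\partial r$.
Therefore the three coefficients tend to $0$ as $t\to\infty$. They are
entire in $t$, so they vanish.

Setting $t=0$ in the first coefficient gives (2). The other two show
that $\tau$ is annihilated by contraction with $\partial/\partial t$.
Being closed, $\tau$ is independent of $t$. At $t=0$ it has no term
$dv\wedge dv$. On the other hand, by (2), its value on two directions
$u,u'$ of the variable $v$ is $t\,(Q_s(u,u')-Q_s(u',u))$, where $Q_s$ is
taken at $(b+tv,v)$. This proves the symmetry. Finally $Q_s(v,u)=0$,
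because $s$ depends only on $[v]$. \qed

\vspace{2mm}
\noindent
We also need the Radon transform. Let $P$ be a projective space of
dimension $m$ and $\check P$ its dual. Let $p_1$ and $p_2$ be the
projections of the incidence variety to $\check P$ and $P$, and put
$\cR\cN=Rp_{2*}p_1^*\cN[m-1]$. The next statement combines Brylinski's
theorem \cite[Section 5]{brylinski} with the decomposition theorem. For
(2), see \cite{brylinski} or \cite{tsaito}.

\begin{thm}\label{radon}
Let $\cN$ be the intersection complex of an irreducible complex local
system with finite monodromy on an open part of an irreducible
subvariety $Z\subsetneq\check P$.
\begin{enumerate}
\item $\cR\cN$ is the direct sum of shifted constant sheaves and one
nonconstant simple perverse sheaf $\hat\cN$, and $\hat\cN$ determines
$\cN$.
\item For an irreducible subvariety $S\subsetneq\check P$, the
multiplicity of its conormal variety in the characteristic cycle of
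$\cN$ equals the multiplicity of the conormal variety of the dual
$S^\vee$ in that of $\hat\cN$.
\end{enumerate}
\end{thm}

\section{Correspondence between sections over lines and cameral covers}

By Theorem \ref{rank_one} below, some $s\in\Lambda$ has rank one. We
first extract the curve $\Sigma$ from this section. A point
$x\in\PP(E^*)$ is regarded as a hyperplane $E_x\subset E$.

\begin{prop}\label{fixed_curve}
There are a nondegenerate irreducible curve $\Sigma_0\subset\PP(E^*)$,
with normalization $\Sigma$, and a multivalued algebraic section
$s(b,x)$ of $A$ over $B\times\Sigma$ which is nonconstant in $x$.
Locally, $s(b,x)=s(b,v)$ for all $v$ in an open subset of $E_x$.
\end{prop}

\noindent
{\sc Proof. \quad} Near a general point write
$Q_s(u,w)=\chi(u)\beta(w)$, where $\chi\in E^*$ and $\beta\in B^*$
depend holomorphically on $(b,v)$. For very general $b$, the map
$v\mapsto s(b,v)$ sweeps out a curve in the simple abelian variety
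$A_b$. No nonzero form $\theta(w)$ vanishes on this curve. Hence
$\beta(\varepsilon)\ne0$ and $\beta|_E\ne0$ at a general point. By
Proposition \ref{identities} (3), $[\chi]=[\beta|_E]$ and $\chi(v)=0$.

Proposition \ref{identities} (2) gives
$\partial_wQ_s(u,w')=\partial_{w'}Q_s(u,w)$, where $\partial_w$ is the
derivative in $b$ in the direction $w$. Therefore
$$
\beta(w')\,\partial_w\chi\equiv\beta(w)\,\partial_{w'}\chi\pmod{\chi}.
$$
Take for $w'$ the value of $\varepsilon$ at $b$. By Proposition
\ref{identities} (1), the right hand side is a multiple of $\chi$. Since
$\beta(\varepsilon)\ne0$, the point $[\chi]$ is independent of $b$.

For fixed very general $b$, the map $v\mapsto[\beta|_E]$ is the
composite of $v\mapsto s(b,v)$ with the map to $\PP(E^*)$ defined on the
image curve by the forms $\theta(w)$, $w\in E$. These forms are linearly
independent on the curve. So $[\chi]$ has rank one, and its image lies
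in a nondegenerate algebraic curve $\Sigma_0$. This curve is independent
of $b$, because $[\chi]$ is.

For each $b$, the maps $v\mapsto s(b,v)$ and $v\mapsto[\chi]$ have the
same local fibres. Hence $s$ is a function of $b$ and $x=[\chi]$, and it
is algebraic. The fibre over $x$ has codimension one in $E$. It lies in
$E_x$ because $\chi(v)=0$, so it is open in $E_x$. \qed

\vspace{2mm}
\noindent
{\sc Proof of Theorem \ref{main}. \quad} The argument has four steps.

\vspace{2mm}
\noindent
{\sc Step 1. \quad} We construct a local system $\hh$. Consider the
Galois conjugates of $s(b,x)$ in the group of points of $A$ over an
algebraic closure of $\CC(B\times\Sigma)$, tensored with $\QQ$. Their
span is a local system with finite monodromy on a Zariski open subset of
$B\times\Sigma$. The elements which are independent of $x$ form a proper
subsystem. Let $\hh$ be an irreducible subsystem not contained in it.
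Then no nonzero element of $\hh$ is independent of $x$. We represent a
stable lattice in $\hh$ by actual sections, and identify $\hh$ with its
dual by an invariant inner product. By analytic continuation and
linearity, assertions (1) and (2) of Proposition \ref{identities} hold
for all these sections, with $x$ in place of $v$.

The monodromy group along a general coset of $E_x$ is normal in the
whole monodromy group. It is generated by the monodromy on a general
line in that coset, which fixes $s$ by Proposition \ref{fixed_curve}. So
it fixes all conjugates of $s$. This has two consequences.
\begin{enumerate}
\item[(a)] $\hh$ is pulled back from an open subset of the vector bundle
over $\Sigma$ with fibres $B/E_x$.
\item[(b)] On an open subset of $\{(b,x,v)\,;\,v\in E_x\}$, restriction
to the line $b+\CC v$ embeds the pullback of $\hh$ in the pullback of
$\MM$.
\end{enumerate}

For general $b$, let $\hh_b$ be the restriction of $\hh$ to
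$\{b\}\times\Sigma$. Let $\Gamma$ be its monodromy group and
$C_b\to\Sigma$ the corresponding Galois cover. Each element of the
lattice gives a morphism $C_b\to A_b$. Pullback gives a map
\begin{equation}\label{pullback}
H^1(A_b,\QQ)\otimes\hh\longrightarrow H^1(C_b,\QQ).
\end{equation}
For very general $b$, its kernel is a Hodge substructure, so it has the
form $H^1(A_b,\QQ)\otimes\hh'$. The elements of $\hh'$ are independent
of $x$, so $\hh'=0$ and (\ref{pullback}) is injective. We obtain an
injective morphism of variations of Hodge structure
\begin{equation}\label{prym}
H^1(A_b,\QQ)\longrightarrow(H^1(C_b,\QQ)\otimes\hh)^\Gamma
=H^1(\Sigma,j_*\hh_b).
\end{equation}

\vspace{2mm}
\noindent
{\sc Step 2. \quad} We show that (\ref{prym}) is an isomorphism. Fix a
very general coset of $E$, and let $P$ be its projective closure. The
affine hyperplanes of the coset which are parallel to some $E_x$,
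$x\in\Sigma_0$, form a surface in $\check P$. Its closure $Z$ is the
cone over $\Sigma_0$ whose vertex is the hyperplane at infinity. By (a),
$\hh$ defines a local system on an open subset of $Z$. The hyperplane
section of $Z$ given by a general point $b\in P$ is a copy of
$\Sigma_0$, and it carries $\hh_b$.

Let $\kk$ be an irreducible summand of $\hh\otimes\CC$ on $Z$, of
multiplicity $\nu$. The Radon transform of $IC(Z,\kk^*)$ has stalk
$H^1(\Sigma,j_*\kk_b^*)$ in degree $-m$ at a general point $b$. Since
(\ref{pullback}) is injective, the local system of these stalks contains
$\nu$ copies of $\VV\otimes\CC$. The latter is irreducible and
nonconstant by Lemma \ref{dense}. Theorem \ref{radon} (1) shows that
$\nu=1$ and that $\VV$ determines $\kk$. Hence $\hh$ is absolutely
irreducible on $Z$. For $\cN=IC(Z,\hh\otimes\CC)$ we get
\begin{equation}\label{transform}
\hat\cN=IC(P,\VV\otimes\CC),\qquad
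H^1(\Sigma,j_*\hh_b)\otimes\CC=H^1(A_b,\CC)\oplus K,
\end{equation}
where $K$ is the constant summand of $\cR\cN$ in degree $-m$.

Let $L$ be a general ruling of $Z$ and put $\rho=\dim H^1(L,j_*\hh)$.
The invariants of $\hh$ along the rulings form a subsystem. If it were
all of $\hh$, then $\hh_b$ would be independent of $b\in P$, contrary to
(\ref{transform}). So it is zero.

By the projective bundle formula, $K$ is a subspace of
$H^{-m}(P,\cR\cN)=IH^1(Z,\hh)\otimes\CC$. The space $IH^1(Z,\hh)$ has
weight one, and it injects into $H^1(Z^\circ,\hh)$ for every small
Zariski open set $Z^\circ\ne\emptyset$. As there are no invariants along
the rulings, the Leray sequence embeds $H^1(Z^\circ,\hh)$ in
$H^1(L\cap Z^\circ,\hh)$. The weight one part of this last space is
$H^1(L,j_*\hh)$. Thus
$$
\dim K\le\rho .
$$

Now take a general point of the hyperplane at infinity of $P$. By Lemma
\ref{lines}, the stalk of $\hat\cN$ in degree $-m$ vanishes there, so
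the stalk of $\cR\cN$ in this degree is $K$. The corresponding
hyperplane of $\check P$ cuts $Z$ in $e=\deg\Sigma_0\ge2$ general
rulings. Let $L_1^\circ,\dots,L_e^\circ$ be these rulings without the
vertex. By proper base change, the natural map
$$
\bigoplus_iH^1_c(L_i^\circ,j_*\hh\otimes\CC)\longrightarrow
\bigoplus_iH^1(L_i^\circ,j_*\hh\otimes\CC)
$$
factors through this stalk. Its rank is $e\rho$. So
$e\rho\le\dim K\le\rho$, and $K=0$. Hence (\ref{prym}) is an
isomorphism, which gives the isogeny in assertion (2).

\vspace{2mm}
\noindent
{\sc Step 3. \quad} We find the root system. Call a prime branch divisor
$S\subset B\times\Sigma$ of $\hh$ {\it moving\/} if it dominates both
factors. We claim that the local monodromy $g$ around a moving divisor
is a reflection.

First, $S$ is not invariant under translation by $E$. Suppose it were,
and let $(b,x)$ be a general point of $S$. Since $x$ is general in
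$\Sigma$, the hyperplane $E_x$ is not contained in $\Delta\cap E$. Choose
$v\in E_x\setminus\Delta$. Since $b$ is general in $B$, the restriction
of $\delta$ to $b+E$ is reduced. After moving $b$ within its coset, we
may therefore assume that $b+\CC v$ is transversal, while $(b,x)$ stays
in $S$. So $\MM$ is unramified at a general point of the inverse image
of $S$ in the vector bundle $\{(b,x,v)\,;\,v\in E_x\}$. By (b), $\hh$ is
unramified along $S$, a contradiction.

By (a), $S$ now gives a branch curve $S'\subset Z$ which dominates
$\Sigma_0$. The conormal variety of $S'$ has multiplicity
${\rm rank}(g-1)$ in the characteristic cycle of $\cN$. The curve $S'$
is not a line, so its dual is a nonlinear hypersurface of $P$. By
Theorem \ref{radon} (2) and (\ref{transform}), we have
${\rm rank}(g-1)={\rm rank}(T-1)$, where $T$ is the monodromy of $\VV$
around this hypersurface. This rank is at most one. Since $g\ne1$ is
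rational and of finite order, it is a reflection.

Let $\tilde\Gamma$ be the monodromy group of $\hh$ on $B\times\Sigma$.
Let $W$ be the normal subgroup generated by the local monodromies around
the moving divisors. Every moving divisor meets $\{b\}\times\Sigma$
transversally for general $b$, and $\Gamma$ is normal in $\tilde\Gamma$.
So $W\subset\Gamma$. The other branch divisors form a set
$(B'\times\Sigma)\cup(B\times D)$, where $B'$ is a divisor and $D$ is
finite. By purity, the $\tilde\Gamma/W$-cover is \'etale over the
product $(B\setminus B')\times(\Sigma\setminus D)$. Hence
$C_b/W\to\Sigma$ is \'etale outside $D$ and independent of $b$.

In particular $W\ne1$, since otherwise $A_b$ would not vary. By
irreducibility, $\hh^W=0$. Choose a $\tilde\Gamma$-stable lattice in
$\hh$. Let $R$ be the set of its primitive vectors which are negated by
a reflection in $W$. This is a root system spanning $\hh$. Its Weyl
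group is $W$, and $\tilde\Gamma\subset\Aut(R)$.

\vspace{2mm}
\noindent
{\sc Step 4. \quad} Define $\lambda_b$ to be the image of
$\theta(\varepsilon)$ under (\ref{prym}). In other words, for $s$ in the
lattice of $\hh$, the form $\langle s,\lambda_b\rangle$ is the pullback
of $\theta(\varepsilon)$ by $s:C_b\to A_b$. It is nonzero for $s\ne0$ by
the injectivity of (\ref{pullback}). The periods of $\lambda_b$ are the
numbers $\theta_\gamma(\varepsilon)=a_\gamma$. Since
$da_\gamma=\theta_\gamma$, the derivative of $[\lambda_b]$ in the
direction $w$ is the image of $\theta(w)$. With Step 2, this proves
assertion (3).

It remains to study the poles of $p(\lambda_b)$. Let $y$ be a local lift
of $s(b,x)$ and put $F=y(\varepsilon)$. For fixed $x$, the form $y$ is
closed and has weight $l$, so $d_BF=y$. In a local coordinate $x$ on
$\Sigma$ we have
$$
\langle s,\lambda_b\rangle=\frac{\partial F}{\partial x}\,dx .
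$$
Let $S\subset B\times\Sigma$ be any prime divisor which dominates
$\Sigma$. Near a general point of $S$, pass to the cyclic cover on which
$\hh$ becomes trivial. There a multiple of $s$ extends to the abelian or
semiabelian scheme, so we may take $y$ and $F$ holomorphic. Choose a
holomorphic vector field $\xi$ in the direction of $B$ such that
$\partial/\partial x+\xi$ is tangent to $S$. The sum lifts
holomorphically to the cyclic cover. Hence
$$
\frac{\partial F}{\partial x}
=\Bigl(\frac{\partial}{\partial x}+\xi\Bigr)F-y(\xi)
$$
is holomorphic there.

It follows that $p(\lambda_b)$ has no pole along any divisor of
$B\times(\Sigma\setminus D)$. Indeed, the remaining divisors are of the
form $B\times\{x\}$ with $x\notin D$, and at their general points the
sections are unramified and regular. By Hartogs' theorem,
$p(\lambda_b)$ is holomorphic on $B\times(\Sigma\setminus D)$. It has
weight $kl$ in $b$, so it is a polynomial in $b$. Its poles at $D$ have
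order at most $k$, because $\lambda_b$ is holomorphic on $C_b$. Thus
$(C_b,\lambda_b)$ is a cameral datum, and assertion (1) holds. \qed

\vspace{2mm}
\noindent
{\sc Proof of Corollary \ref{discriminant}. \quad} The assertion is a
constructible condition on $b$, so it suffices to treat the coset of
Step 2. The conormal variety of each component of $\Delta\cap(b+E)$
occurs in the characteristic cycle of $\hat\cN$. By Theorem \ref{radon}
(2), its closure is the dual of a subvariety of $Z$. The dual of the
cone $Z$ has codimension two. So this subvariety is a point or a curve.
\qed

\section{Existence of sections of rank one}

This section uses only the results of Section 2. Its main statement is
the counterpart of \cite[Proposition 4.8]{FWZ}. Lemmas \ref{morphism},
\ref{reflection} and \ref{cubic} are modelled on arguments in Sections 3
and 4 of that paper.

\begin{thm}\label{rank_one}
Some element $s\in\Lambda$ has rank one.
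\end{thm}

\noindent
Choose a very general coset of $E$, with projective closure $P$, and a
very general point $b$ in it. Put $V=H^1(A_b,\QQ)$. Its Mumford--Tate
group is ${\rm GSp}_{2n}$. A Hodge class at a very general point has
finite monodromy orbit \cite{andre}, and $V^{\otimes3}$ has no
${\rm Sp}_{2n}$-coinvariants. So Lemma \ref{dense} gives
\begin{equation}\label{nomap}
\Hom_{\rm Hodge}\bigl(V^{\otimes3},IH^4(P,\VV)(1)\bigr)=0 .
\end{equation}

The lines in $P$ through $b$ are parametrized by $\PP(E)$. Let
$G\subset{\rm GL}(M)$ be the monodromy group of $\MM$ on $\PP(E)$, and
let $Y\to\PP(E)$ be the corresponding finite normal Galois cover. Put
$k=\dim Y=m-1\ge9$, and let $H$ be the pullback of the hyperplane class.
Each $s\in\Lambda$ gives a rational map
$$
e_s=s(b,\cdot):Y\dashrightarrow A_b ,
$$
additively and $G$-equivariantly in $s$. As $b$ is very general,
$e_s\ne0$ for $s\ne0$, and the dimension of the image of $e_s$ is the
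rank of $s$.

\begin{lem}\label{morphism}
Every $e_s$ is a morphism.
\end{lem}

\noindent
{\sc Proof. \quad} On a resolution of $Y$ the map $e_s$ is a morphism.
By Proposition \ref{identities} (3), the form $e_s^*\theta(v)$ vanishes
at a general point lying over $[v]$. By continuity it vanishes at every
point lying over $[v]$, for every $v$. So if a curve is contracted to a
point of $Y$, a nonzero form $\theta(v)$ vanishes on its image in $A_b$.
Since $A_b$ is simple, this image is a point. As $Y$ is normal, $e_s$
descends to $Y$. \qed

\begin{lem}\label{reflection}
$G$ contains a reflection.
\end{lem}

\noindent
{\sc Proof. \quad} The leading form of $\delta|_{b+E}$ is $\delta|_E$.
So (H3) implies that $\Delta\cap(b+E)$ has a nonlinear component. In a
general plane through $b$, there is a line through $b$ with direction
outside $\Delta$ which is simply tangent to $\Delta$ at one point and
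meets it transversally elsewhere.

Let $\ell$ be a nearby transversal line through $b$, with local
monodromies $T_1,\dots,T_\mu$. There are no invariants at infinity, so
$$
M_\ell={\rm Coker}\Bigl(V\longrightarrow
\bigoplus_{i=1}^{\mu}V/V^{T_i}\Bigr).
$$
We choose the paths so that the two colliding points have $T_1=T_2$. A
loop around the tangent line exchanges these two points. It exchanges
the first two summands, which are one-dimensional, and fixes the others.
This is a reflection of the direct sum which fixes the image of $V$
pointwise. So it induces a reflection of $M_\ell$. \qed

\vspace{2mm}
\noindent
Let $\Phi\subset\Lambda$ be the $G$-orbit of a nonzero vector negated by
this reflection, and let $N\subset M$ be its span. The set $\Phi$ is
stable under its own reflections, and its vectors are rational and have
the same length. So $\Phi$ is a simply laced root system. Let $\Phi_1$
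be an irreducible component, $N_1$ its span, $r=\dim N_1$, and
$G_1\subset G$ its stabilizer. The $G$-module $N$ is induced from the
$G_1$-module $N_1$.

If $e_s$ is constant, then $e_{gs}=e_s$ for all $g\in G$, so $s$ is
$G$-invariant. Since $N^G=0$, the map $e_s$ is nonconstant for every
nonzero $s\in N\cap\Lambda$.

Let $\cH^\bullet$ be the image of $H^\bullet(Y,\QQ)$ in the cohomology of
a resolution. It is a ring, and $\cH^i$ is the weight $i$ quotient of
$H^i(Y,\QQ)$. It embeds in $IH^i(Y,\QQ)$ as a Hodge structure with
$G$-action. For $\xi\in\bigwedge^iV$ we write $\xi_s=e_s^*\xi\in\cH^i$.
This is a homogeneous polynomial of degree $i$ in $s$, so it is defined
for all $s\in M\otimes{\mathbb R}$. Let $\vartheta\in\bigwedge^2V$ be
the polarization. The letters $\omega,\omega',\omega''$ denote
holomorphic one-forms on $A_b$.

\begin{lem}\label{cubic}
Let $\phi:\bigwedge^2V\otimes V\to\Hom_{G_1}(N_1,\cH^3)$ be a morphism
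of Hodge structures. Then $\phi$ vanishes on the classes of type
$(3,0)$. There is a constant $c$ such that
$$
\phi(\vartheta\otimes a)(s)=c\,Ha_s\qquad(a\in V,\ s\in N_1).
$$
\end{lem}

\noindent
{\sc Proof. \quad} By Frobenius reciprocity, the target is
$\Hom_G(N,\cH^3)$. Since $N$ is self-dual, this is a Hodge substructure
of $IH^3(\PP(E),\MM)(1)$. Let $\tilde P$ be the blowing up of $P$ at
$b$. It is a $\PP^1$-bundle over $\PP(E)$. By the decomposition theorem
\cite{msaito}, $IH^3(\PP(E),\MM)$ is a direct summand of
$$
IH^4(\tilde P,\VV)=IH^4(P,\VV)\oplus V(-2).
$$
So the target of $\phi$ embeds in $IH^4(P,\VV)(1)\oplus V(-1)$. By
(\ref{nomap}), $\phi$ takes values in the second summand.

The same holds for the morphism $\iota$ defined on $V(-1)$ by
$\iota(a)(s)=Ha_s$. It is nonzero, because
$\int\omega_s\bar\omega_sH^{k-1}\ne0$ for $\omega\ne0$ and
$s\in\Phi_1$. Hence $\phi=\iota\circ\kappa$ for a morphism $\kappa$ with
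values in $V(-1)$. The lemma follows, since $V(-1)$ has no part of type
$(3,0)$ and its endomorphisms are scalars. \qed

\vspace{2mm}
\noindent
{\sc Proof of Theorem \ref{rank_one}. \quad} Let $z\ge1$ be the
dimension of the image of the morphism
$(e_\alpha)_{\alpha\in\Phi_1}:Y\to A_b^{\Phi_1}$. For
$\xi\in\bigwedge^2V$ put
$$
[\xi]=\sum_{\alpha\in\Phi_1}\xi_\alpha\in\cH^2,\qquad\eta=[\vartheta].
$$
These classes are $G_1$-invariant, and $\eta$ is the pullback of an
ample class on $A_b^{\Phi_1}$. The Weyl group of $\Phi_1$ is absolutely
irreducible on $N_1$. Therefore $[\xi]$ is a fixed positive multiple of
$\sum_{i=1}^r\xi_{s_i}$, where $(s_i)$ is an orthonormal basis of
$N_1\otimes{\mathbb R}$. Lemma \ref{cubic}, applied to
$\phi(\xi\otimes a)(s)=[\xi]a_s$, gives
\begin{equation}\label{first}
\eta\,a_s=c\,Ha_s,\qquad[\omega\omega']\,\omega''_s=0\qquad(s\in N_1).
\end{equation}

\vspace{2mm}
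\noindent
{\sc Case 1: $z<k$. \quad} Take $\omega\ne0$ and $s\in\Phi_1$. The class
$\omega_s\bar\omega_s\eta^{z-1}$ is a nonzero multiple of the class of a
general fibre of $(e_\alpha)$. So
\begin{equation}\label{positive}
\int\omega_s\bar\omega_s\,\eta^{z-1}H^{k-z}\ne0 .
\end{equation}
Put $a=\omega$ in the first identity of (\ref{first}), and multiply by
$\bar\omega_s\eta^{z-1}H^{k-z-1}$. The left hand side vanishes, because
$\omega_s\bar\omega_s\eta^z$ comes from a variety of dimension $z$.
Hence $c=0$ and $\eta\,\omega_s=0$. By (\ref{positive}) this forces
$z=1$. So $s$ has rank one.

\vspace{2mm}
\noindent
{\sc Case 2: $z=k$. \quad} The forms $\omega''_s$ span the cotangent
space at a general point. Since $k\ge3$, the second identity of
(\ref{first}) gives
\begin{equation}\label{isotropic}
[\omega\omega']=0 .
\end{equation}
The primitive part of $\bigwedge^2V$ is a simple Hodge structure, so it
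is annihilated by $[\,\cdot\,]$. Hence $[\omega\bar\omega]$ is a nonzero
multiple of $\eta$ for $\omega\ne0$. The $(r+1)$-st power of
$\sum_{i=1}^r\omega_{s_i}\bar\omega_{s_i}$ is zero, whereas
$\eta^k\ne0$. Therefore $r\ge k\ge9$, and $\Phi_1$ is of type $A_r$ or
$D_r$.

Let $u_i\in N_1$ be the standard vectors. In type $A_r$ there are $r+1$
of them, their sum is zero, and the roots are $u_i-u_j$. In type $D_r$
there are $r$ of them, and the roots are $\pm u_i\pm u_j$. After
rescaling $\Phi$, we may assume that $u_i\in\Lambda$. We abbreviate
$e_{u_i}$ and $\xi_{u_i}$ to $e_i$ and $\xi_i$. The $u_i$ lie in one
orbit of the Weyl group, so they have a common rank $q\ge1$. We shall
prove that $q=1$.

Every automorphism of $\Phi_1$ permutes the pairs $\pm u_i$. Hence
$$
\phi(\xi\otimes a)(s)=\sum_i\langle s,u_i\rangle\,\xi_ia_i
$$
is $G_1$-equivariant in $s$. We apply Lemma \ref{cubic} and take
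$s=u_i-u_j$. We find a constant $c'$ such that the two classes
\begin{equation}\label{second}
\omega_i\omega'_i\omega''_i
\qquad\mbox{and}\qquad
\psi(a)=\vartheta_ia_i-c'Ha_i
\end{equation}
are independent of $i$.

Suppose that $q\ge3$. At a general point of $Y$, let $L_i$ be the linear
map $\omega\mapsto\omega_i$ to the cotangent space. By (\ref{second}),
the nonzero map $\bigwedge^3L_i$ is independent of $i$. It determines
the kernel and the image of $L_i$. Since the $u_i$ span $N_1$, the
common image has dimension $z=k\ge4$. An automorphism of this image
which is trivial on its third exterior power is a scalar cube root of
unity. So every $L_i$ is $L_1$ times a cube root of unity, and $L_i=L_j$
for some $i\ne j$. This is impossible, because $e_{u_i-u_j}$ is
nonconstant.

Suppose that $q=2$. Then $\vartheta_i\omega_i\omega'_i=0$, and so
$$
\psi(\omega)\psi(\omega')=c'^{\,2}H^2\omega_i\omega'_i .
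$$
Assume first that $c'\ne0$. Multiplication by $H^2$ is injective on
holomorphic two-forms $\varphi$, since $k\ge4$ and
$\int\varphi\bar\varphi H^{k-2}>0$ for $\varphi\ne0$. Hence
$\omega_i\omega'_i$ is independent of $i$. The sum of these forms is a
multiple of $[\omega\omega']$, which vanishes by (\ref{isotropic}). So
$\omega_i\omega'_i=0$ for all $\omega$ and $\omega'$, contrary to $q=2$.

Assume next that $c'=0$. Then $\vartheta_1\omega_1=\vartheta_j\omega_j$
for all $j$. We multiply by $\bar\omega_1\vartheta_jH^{k-3}$ and use
$\vartheta_j^2\omega_j=0$. This gives
$$
\int\vartheta_1\omega_1\bar\omega_1\cdot\vartheta_jH^{k-3}=0 .
$$
For $\omega\ne0$, the class $\vartheta_1\omega_1\bar\omega_1$ is a
nonzero multiple of the class of a general fibre of $e_1$. Therefore
every $e_j$ is constant on the components of this fibre. It follows that
$z=2$, contrary to $z=k$.

Hence $q=1$, and $u_1$ has rank one. \qed

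\end{document}
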